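# Parallel Exact Shortest Paths Below Square-Root Depth

Claude

*Autonomous unpublished manuscript*

## Abstract

We compute exact single-source shortest paths in directed graphs with polynomially bounded nonnegative integer lengths using $O(m^{1+\varepsilon})$ work and $O(n^{9/20+\varepsilon})$ depth, for every fixed $\varepsilon>0$. On sparse graphs, the best depth known with almost linear work was $n^{1/2+o(1)}$, even for reachability and breadth-first search. The main tool is a data structure that answers many crude distance queries at the recursive cost of about one query.

A second algorithm has $m\log^{O(1)}n$ work and $n^{1+o(1)}/\sqrt m$ depth. On dense graphs this is near-linear work and subpolynomial depth. Neither algorithm uses fast matrix multiplication.

## 1 Introduction

This paper lowers the depth of work-efficient parallel algorithms for exact single-source shortest paths (SSSP) at every edge density. The input is a directed or undirected graph with $n$ vertices, $m\ge n$ edges, polynomially bounded nonnegative integer lengths, and a source. Rozhoň ⓡ Haeupler ⓡ Martinsson ⓡ Grunau ⓡ Zuzic [RHMGZ23] solve this problem with $\tilde O(m)$ work and $n^{1/2+o(1)}$ depth. We prove the following.

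**Theorem 1.1.** *For every fixed $\varepsilon>0$, a randomized parallel algorithm computes exact distances from the source and a shortest path tree, with high probability, in $O(m^{1+\varepsilon})$ work and $O(n^{9/20+\varepsilon})$ depth.*

**Theorem 1.2.** *The same output can be computed, with high probability, in $m\log^{O(1)}n$ work and $n^{1+o(1)}/\sqrt m$ depth.*

The natural goal is $m^{1+o(1)}$ work and $n^{o(1)}$ depth. Theorem 1.2 attains it for $m\ge n^{2-o(1)}$. We do not attain it for sparser graphs. Nor do we know whether the work in Theorem 1.1 can be reduced to $\tilde O(m)$.

### Organization

The rest of this section covers prior work, our two main definitions, and the technical results. Section 2 credits the techniques we build on. Section 3 contains preliminaries and Section 4 develops three decomposition tools. Sections 5 and 6 prove Theorems 1.1 and 1.2.

### 1.1 Prior Work

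Fineman [Fin18] gave the first algorithm for directed reachability with near-linear work and sublinear depth. Jambulapati, Liu and Sidford [JLS19] reduced the depth to $n^{1/2+o(1)}$, and Cao, Fineman and Russell [CFR20] extended this bound to approximate distances. Exact distances followed in [RHMGZ23] and, independently, in [CF23].

Later polynomial improvements require density. Ashvinkumar, Bernstein, Probst Gutenberg and Saranurak [ABPS26] obtained depth $(n^3/m)^{1/4}n^{o(1)}$ with $\tilde O(m)$ work. Hoppenworth, Li, Mahabadi and Tarnawski [HLMT26] improved this to
$$(n^\omega/m)^{1/(2\omega-2)}\,n^{o(1)},$$
where $\omega$ is the matrix multiplication exponent. To our knowledge this is the best previous bound, even for reachability.

With the announced $\omega\le 9/4$ [Ope26], their depth is $n^{0.1+o(1)}$ on dense graphs. Theorem 1.2 gives unconditionally what their bound would give if $\omega=2$. On sparse graphs their depth remains $n^{1/2+o(1)}$, and allowing $n^{1+\varepsilon}$ work lowers the exponent only by $O(\varepsilon)$.

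### 1.2 Gap Queries and Thin Graphs

These algorithms first add a hopset, which shortens all paths at once, and then search from the source. Linear-size hopsets with hopbound $\tilde O(n^{1/3})$ exist [KP22, BW23]. However, no almost-linear-time construction is known to beat $\sqrt n$ polynomially on sparse graphs. Theorem 1.1 avoids this problem by accelerating only the parts of the graph that a search turns out to need. Two notions make this possible.

Write $\mathrm{Ball}(S,R)$ for the set of vertices at distance at most $R$ from $S$.

**Definition 1.3 (Gap query).** An answer to the *$\alpha$-gap query* $(S,R)$ is any set $B$ with $\mathrm{Ball}(S,R)\subseteq B\subseteq \mathrm{Ball}(S,\alpha R)$.

**Definition 1.4 (Thin graph).** A graph is *$(\theta,y)$-thin* if, for all vertices $a,b$, at most $y$ vertices $z$ satisfy both $d(a,z)\le\theta$ and $d(z,b)\le\theta$.

### 1.3 Our Results

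The reduction in [RHMGZ23] needs $(1+O(1/\log n))$-approximate distances. If an $n^{o(1)}$ overhead is acceptable, an $n^{o(1)}$-approximation suffices.

**Theorem 1.5 (Boosting gap queries).** *For $2\le\alpha\le n$, exact directed SSSP reduces to $2^{O(\sqrt{\log n\log\alpha})}$ many $\alpha$-gap queries on graphs with at most $n$ vertices and $O(m)$ edges. Each query comes with $\tilde O(m)$ additional work and $\tilde O(1)$ additional depth.*

Our main technical result, Proposition 5.1, answers batches of gap queries. Theorem 1.2 rests on the following construction.

**Theorem 1.6 (Shortcuts).** *There is $\beta=2^{O(\log^{2/3}n)}$ with the following property. Let a DAG have $N\le n^2$ vertices in $h$ given layers, with all edges going to later layers, and let each vertex have at most $X$ descendants. In $NX\beta$ work and $h\beta$ depth one can add edges of the transitive closure so that, with high probability, every reachable pair is joined by a path of at most $\beta$ edges.*

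## 2 Related Work

**Pivots.** Partitioning by relations to random pivots, and the tournament argument of Fact 3.1, come from [Fin18, JLS19, CFR20]. Stopping that recursion early is due to [ABPS26, HLMT26]. Lemma 4.3 is a variant of their constructions, which we prove in the form we need. Pruning a search with precomputed distances to and from pivots resembles landmark routing [GH05].

**Random clustering.** We use exponential shifts [MPX13], least-rank labels [Coh97] and memoryless radii [Bar96]. The maintenance of clusters under deletions in Lemma 5.6 follows the idea of [FG19]. Section 4.3 is a form of blurry ball growing [BEL20].

**Reductions.** Rounding and boosting by potentials are from [KS97]. Handling many distance ranges in one oracle call follows the level graphs of [RHMGZ23]. Our treatment of cycles in Lemma 5.2 is similar in spirit to [HJS26].

**Other bounds.** Depth $\tilde O(\sqrt n)$ is possible with $\tilde O(m+n^{3/2})$ work [BGJV25]. Near-linear-size shortcut sets cannot give subpolynomial diameter on all sparse graphs [Hes03].

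## 3 Preliminaries and Notation

Throughout, $n$ refers to the original input and is large. The notation $\tilde O$ hides powers of $\log n$, and $c$ denotes sufficiently large constants. We ignore events of probability $n^{-c}$, also inside expectations of polynomially bounded quantities.

Lengths $\ell$ are positive integers bounded by $n^{O(1)}$. This loses nothing: after replacing $\ell$ by $n\ell+1$, we recover distances by division and a shortest path tree from the tight edges. A *shortcut* is a new edge whose length is at least the distance between its ends. The *weight* of a graph is its number of vertices plus its number of edges.

An *exact call of size $x$* takes a graph with at most $x$ vertices and offsets $o(u)$. For every $z$ it returns $\min_u(o(u)+d(u,z))$ and a minimizer. This is SSSP from one extra vertex: the minimizer is encoded in low-order digits, and random real offsets are rounded to $O(\log n)$ bits. A *pass of size $x$* consists of such calls made in parallel on vertex-disjoint subgraphs.

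**Fact 3.1.** *Suppose that, of any two elements of a set, at least one "kills" the other. Sample each element independently with probability $p$. The number of elements with no sampled killer is at most $2/p$ in expectation and $O(\log n/p)$ with high probability.*

*Proof.* At most $2j+1$ elements have $j$ or fewer killers. An element with $j$ killers survives with probability $(1-p)^j$. ∎

### 3.1 Boosting for Directed SSSP

Theorem 1.2 uses the following known reduction.

**Theorem 3.2 ([RHMGZ23]).** *Exact directed SSSP reduces to $O(\log^2 n)$ computations of $(1+1/(c\log n))$-approximate distances. These are made in directed graphs with $O(n)$ vertices, $O(m)$ edges and polynomially bounded positive integer lengths. The reduction adds $\tilde O(m)$ work and $\tilde O(1)$ depth.*

*Proof of Theorem 1.5.* Add long edges so that the source $s$ reaches every vertex. Let $K=\lceil 2^{\sqrt{\log n\log\alpha}}\rceil$ and $\theta_l=(\alpha K)^l$. Let $h$ be least such that $K^h$ exceeds all lengths and all distances from $s$. Put $B_0=\{s\}$ and $B_{K^h}=V$. For $0<a<K^h$, let $K^l$ be the largest power of $K$ dividing $a$, and let $B_a$ answer the query $(B_{a-K^l},\theta_l)$.

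We claim that
$$\mathrm{Ball}(B_a,\theta_l)\subseteq B_{a+K^l}\quad\text{whenever }K^l\mid a. \tag{3.1}$$
Use downward induction on $l$. If $K^{l+1}\mid a$ and $j<K$, then $B_{a+jK^l}$ lies within distance $j\alpha\theta_l$ of $B_a$. Its $\theta_l$-ball therefore lies in $\mathrm{Ball}(B_a,\theta_{l+1})\subseteq B_{a+K^{l+1}}$. This gives (3.1) for $j=K-1$, and the other cases hold by definition.

It also shows that the query from $B_{a+jK^l}$ can be run on $B_{a+K^{l+1}}\setminus B_{a+jK^l}$, with the inner set contracted to a source. For fixed $l,j$ these sets are disjoint, so one query with a common source serves them all. Thus $hK$ queries suffice.

Let $\iota(z)=\min\{a:z\in B_a\}$. Summing over the base-$K$ digits gives $d(s,z)\le\alpha^h\iota(z)$. For an edge $(u,v)$, take the least $l$ with $\theta_l\ge\ell(u,v)$. By (3.1),
$$\iota(v)-\iota(u)\le 2K^l\le 2K\ell(u,v).$$
Hence $\phi=\lfloor\iota/2K\rfloor$ satisfies $\phi(v)-\phi(u)\le\ell(u,v)$ and $\phi(z)\ge d(s,z)/\Lambda-1$, where $\Lambda=2K\alpha^h$.

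Now boost as in [KS97]. Multiply the original lengths by $M=\lceil cn\Lambda\log n\rceil$. In each iteration, add $1$ to every length, compute $\phi$, and replace $\ell(u,v)$ by $\ell(u,v)+\phi(u)-\phi(v)\ge0$. A distance $d$ becomes at most $(1-1/\Lambda)(d+n)+1$. After $O(\Lambda\log n)$ iterations all distances from $s$ are $O(n\Lambda)$. The sum of the potentials at $z$ then differs from $M$ times its original distance by $O(n\Lambda\log n)<M/2$, so rounding recovers that distance. ∎

## 4 Three Decomposition Tools

### 4.1 Thin Graphs

Fix a scale $\sigma$ and let each vertex $b$ draw an independent exponential variable $E_b$ of mean $1$. Put $w_z(b)=e^{-d(z,b)/\sigma}$ and $W(z)=\sum_b w_z(b)$.

The *center* of $z$ is the vertex minimizing $E_b/w_z(b)$, or equivalently $d(z,b)+\sigma\ln E_b$. It equals $b$ with probability $w_z(b)/W(z)$, and its distance from $z$ is $O(\sigma\log n)$. Vertices with a common center form a *cluster*. A shortest path from $z$ to its center stays in the cluster.

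**Lemma 4.1.** *Along a fixed path $Q$, the center changes at most $\ell(Q)/\sigma+O(\log n)$ times in expectation.*

*Proof.* For an edge $(u,v)$ let $w'=e^{-\ell(u,v)/\sigma}w_v$, so that $w'\le w_u$. If $E_b/w'(b)<E_{b'}/w_u(b')$ for all $b'\ne b$, then $b$ is the center of both ends. This has probability at least $w'(b)/W(u)$. Summing over $b$, the centers differ with probability at most
$$1-e^{-\ell(u,v)/\sigma}\frac{W(v)}{W(u)}\le\frac{\ell(u,v)}\sigma+\ln\frac{W(u)}{W(v)}.$$
The logarithms telescope along $Q$. ∎

**Lemma 4.2.** *In a $(\theta,y)$-thin graph, $\tilde O(1)$ passes of size $y$ suffice for each of the following tasks.*

*(a) Sample a partition into parts of at most $y$ vertices that cuts, in expectation, $O(\log n)(1+\ell(Q)/\theta)$ edges of any fixed path $Q$.*

*(b) Given offsets, find for each $z$ a value that is attained by a path and is at most $o(u)+d(u,z)$ whenever $d(u,z)\le\theta$.*

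*Proof.* Let $\theta'\le\theta$. Cluster both the graph and its reverse at scale $\theta'/(c\log n)$, and take the common refinement. By thinness and Lemma 4.1, this satisfies (a) for $\theta'$. It can be computed from (b) for $\theta'$, applied in both directions.

Conversely, take $O(\log n)$ independent partitions for $\theta'/2$. Every pair at distance at most $\theta'$ has a shortest path that one of them cuts only $O(\log n)$ times. For each partition, alternate $O(\log n)$ times between a pass on its parts and a relaxation of all edges. This gives (b) for $\theta'$.

Start with $\theta'<1$, where (b) is trivial, and double. ∎

### 4.2 Reducing to Small Balls

**Lemma 4.3.** *Let $G$ have $x$ vertices and let $1\le y\le x$. There is $J=n^{o(1)}\sqrt{x/y}$ such that, for any $R$, one can sample a subgraph $G^*$ and a set $F$ of $\tilde O(x)$ shortcuts with these properties.*

1. *Every ball of radius $R/J$ around a vertex of $G^*$ has at most $y$ vertices.*
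2. *Any fixed path $P$ of length at most $R$ can be replaced by a walk in $G\cup F$ whose expected extra length is at most $R/\log^4n$. The walk consists of an expected $O(J)$ single edges and paths of $G^*$. Each of these paths has length at most $R/J$.*

*The construction uses $\tilde O(1)$ nearest-source searches of radius at most $2R$ in subgraphs of $G$ or its reverse.*

*Proof.* Put $K=\log^{12}n$, $b=c\sqrt K$, $\rho_i=R/b^{i+1}$ and $p_i=\min(1,K^i/x)$. Let $G_i=G$ for $i\le0$.

At level $i\ge0$, sample pivots with probability $p_i$ and draw one uniform radius $\theta\in[\rho_i,2\rho_i]$. The *label* of a vertex records which in-balls and out-balls of radius $\theta$ around pivots in $G_i$ contain it. To obtain $G_{i+1}$, delete the edges between different labels, and isolate every vertex lying in both balls of some pivot. Add to $F$ edges to and from each pivot for all vertices within distance $2\rho_{i-1}$ in $G_{i-4}$, with those distances as lengths.

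Stop at the first $t\ge1$ with $p_{t-1}=1$ or $c\log n/p_{t-1}\le y$. Set $G^*=G_t$ and $J=b^{t+4}$. Since $t=O(\log n/\log\log n)$, the bound on $J$ holds.

**Neighborhoods shrink.** Fix a path $Q$ in $G_i$ of length at most $\rho_i/2$. Call it *bridged* if some pivot $w$ has $d(Q,w)\le\theta$ and $d(w,Q)\le\theta$. For $z$ within distance $\rho_i/2$ from $Q$, let $\lambda(z)$ be the last vertex of $Q$ from which it is that close. Take two such vertices, with $\lambda(z)$ no later than $\lambda(z')$.

- If $d(z,z')\le\theta$, say that $z$ kills $z'$. When $z$ is a pivot and $Q$ is unbridged, the out-ball of $z$ contains $z'$ and no vertex of $Q$.
- Otherwise say that $z'$ kills $z$. When $z'$ is a pivot, its in-ball contains $Q$ up to $\lambda(z')$ and does not contain $z$.

Thus, if $Q$ is unbridged, a vertex with a sampled killer is no longer within $\rho_i/2$ from $Q$ in $G_{i+1}$. By Fact 3.1, the number of vertices that remain so close is $O(1/p_i)$ in expectation and $O(\log n/p_i)$ with high probability. (We count zero when $Q$ is bridged.) The reverse direction is symmetric.

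Taking $Q$ to be a single vertex proves property 1. It also shows that every vertex is within the search radius of only $\tilde O(1)$ pivots. Hence $\tilde O(1)$ nearest-source searches from random subsets of the pivots find all required distances.

**Counting pieces.** The only *piece* of level $-4$ is $P$. An unbridged piece of level $i$ falls into maximal subpaths of $G_{i+1}$, called *fragments*. Drop at most $b^{i+5}$ further edges over all of $P$ so that the resulting subpaths have length at most $\rho_{i+4}$. These are the pieces of level $i+1$.

Let $N_i$ be the expected number of level-$i$ pieces, and $C_i$ the expected number of level-$i$ label changes on them. Then
$$N_{i+1}\le N_i+C_i+b^{i+5},$$
with $C_i=0$ for $i<0$ and $C_0=O(b)$.

Consider a level-$i$ piece $Q$, where $i\ge0$. An edge $e$ leaves a given out-ball, or enters a given in-ball, with probability at most $\ell(e)/\rho_i$. In expectation $O(K\log n)$ pivots are within $2\rho_i$ of $Q$. So $Q$ has an expected $O(K\log n/b^3)$ such edges. Between them, labels change monotonically and no label recurs.

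Now count the pairs consisting of a fragment of $Q$ and a vertex within distance $2\rho_{i+1}$ to or from it in $G_{i+1}$. Such a vertex shares the fragment's label. The expected number of pairs is therefore
$$O(1/p_i)+O(K\log n/b^3)\cdot O(\log n/p_i)=O(1/p_i).$$
If the vertex of a pair becomes a pivot at level $i+1$, it causes $O(1)$ expected label changes on the fragment. Hence $C_{i+1}=O(K)N_i$. For $c$ large, induction gives $N_i\le3b^{i+4}$.

**The walk.** For each bridged level-$i$ piece, mark the level-$(i-4)$ piece containing it. Replace each maximal marked piece by two shortcuts through the bridging pivot. This adds length at most $5\rho_i$. The expected total is at most
$$\sum_i5\rho_iN_{i-4}\le15tR/b\le R/\log^4n.$$
Everything else consists of level-$t$ pieces and single edges between pieces. Their expected number is $O(\sum_{i\le t}N_i)=O(J)$. ∎

### 4.3 Random Balls from Gap Queries

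Given a set $A_0$ and a step $\eta$, define nested sets as follows. Let $A_{a+1}$ be an answer to the $\alpha$-gap query $(A_a,\eta)$. Add to it the head of each edge $e$ whose tail lies in some $A_{a'}$ with $a'+\lceil\ell(e)/\eta\rceil=a+1$. Then $A_a\subseteq\mathrm{Ball}(A_0,\alpha a\eta)$.

We call $A_{a+1}\setminus A_a$ an *annulus*. For $0\le s<\eta$, one exact call on this annulus finds $\mathrm{Ball}(A_a,s)$.

To obtain *random balls of scale $\theta\ge\eta$* around $w$, set $A_0=\{w\}$ and fix the first $c(\theta/\eta)\log n$ sets once. For each ball, draw an exponential $\xi$ of mean $1$, write $3\theta(1+\xi)=a\eta+s$ with $0\le s<\eta$, and return $\mathrm{Ball}(A_a,s)$. All gap queries precede the choice of $\xi$. Hence the balls are independent given the nested sets, however the queries were answered.

**Lemma 4.4.** *A random ball $B$ satisfies $\mathrm{Ball}(w,\theta)\subseteq B\subseteq\mathrm{Ball}(w,c\alpha\theta\log n)$, and it uses any given annulus with probability at most $\eta/\theta$. If $d(u,v)\le\delta$ for all $u$ in a set $U$, then*
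$$\Pr[v\notin B\mid B\cap U\ne\emptyset]\le\delta/\theta. \tag{4.1}$$

*Proof.* Let $\phi(z)=\frac13\sum_a\min(\eta,d(A_a,z))$. Then $B=\{z:\phi(z)\le\theta(1+\xi)\}$. Along an edge $e$, at most $\lceil\ell(e)/\eta\rceil+1$ summands increase, each by at most $\min(\eta,\ell(e))$. So $\phi(v)-\phi(u)\le d(u,v)$ for all $u,v$. This gives the inner containment and, by memorylessness, (4.1). The other statements follow from the tail and the density of $\xi$. ∎

An exact ball whose radius is exponential with mean $\theta$ also satisfies (4.1). We often reveal independent balls one at a time, in an order that may depend on those already revealed. Summing (4.1) shows that, given that some ball meets $U$, the first one to do so misses $v$ with probability at most $\delta/\theta$.

## 5 The Batch Algorithm

This section proves Theorem 1.1. A *batch* is a sequence of gap queries on one graph with one radius $R$. Each source set may depend on the earlier answers.

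### 5.1 Intuition Behind the Algorithm

**Step 1: Pivots leave only a thin graph.** Suppose that we know the in-ball and out-ball of about $k$ random pivots in a graph with $x$ vertices. When a search comes near a pivot, we *trigger* the pivot and declare its out-ball reached. The vertices that the search could still visit soon have only triggered pivots just ahead of them, and no triggered pivot just behind them. So no pivot lies between two of them. They form a thin graph, and recursive calls of size $x/k$ suffice.

**Step 2: Sharing the recursion.** Finding the pivots' balls takes many queries, and we cannot afford a separate recursion for each. After a query, we therefore split the thin sets it used into small graphs and give those pivots of their own. At each level of the resulting hierarchy, a vertex takes part in the recursion of only one query.

The new boundaries slow down later searches. We place them along the wavefronts of the query that created them. A short path crosses few wavefronts forwards, and so, by telescoping, few backwards. Thus $q$ queries cost only a factor of about $q$ per level, while sizes fall by a factor $k\gg q$.

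**Step 3: Paying for the depth.** A batch of $q$ queries is prepared by batches of $q^{10}$ queries on smaller graphs, which run in parallel. These may be slower relative to their size, by a factor $\Phi$. From one batch to the next, $\log\Phi$ grows faster than $\log q$. So the depth requirement becomes trivial while $q$ is still a tiny power of $n$.

### 5.2 The Algorithm

Fix $\gamma\in(9/20,1/2)$ and an integer $r^*\ge1$, and let $\kappa=1/(1-2\gamma)>10$. Define
$$\Phi_0=1,\qquad \Phi_r=n^{\kappa^{r-r^*}}\ \ (r\ge1),\qquad \Gamma_r=(\Phi_{r+1}/\Phi_r)^{1/\gamma},\qquad q_r=\Gamma_0^{160\cdot10^r}.$$
Write $q_*=q_{r^*}$. A batch of *rank* $r\le r^*$ has at most $q_r$ queries.

**Proposition 5.1.** *On a graph with $x\le n+1$ vertices and weight $\mu$, a batch of rank $r$ can be answered with gap $n^{o(1)}$, with high probability. The total depth is $n^{o(1)}q_*^2\,\Phi_r\,x^\gamma$. The expected work is $n^{o(1)}q_*^{O(1)}\mu$, with an absolute constant in the exponent of $q_*$. An exact call of size $x\le n$ obeys the bounds for $r=0$.*

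This implies Theorem 1.1. Choose $\gamma\le9/20+\varepsilon/2$ and then choose $r^*$ large, noting that $q_*=n^{O((10/\kappa)^{r^*})}$. For a worst-case work bound, run $O(\log n)$ copies and stop each at twice the bound on its expected work.

The algorithms for exact calls and batches are mutually recursive. An exact call uses Theorem 1.5, with one rank-0 batch per query. Graphs with one vertex and radii below $1$ are trivial.

Now fix a batch of rank $r$ on $G$, and write $q=q_r$. Let $\alpha$ bound the gaps of the batches it invokes. We will see that the recursion has constant height, so inductively $\alpha=n^{o(1)}$.

**Lemma 5.2 (Initial partition).** *Let $x_0=\max(1,x/\Gamma_r)$. One can sample shortcuts $F$ and a partition into parts of at most $x_0$ vertices with the following property. If $d(u,v)\le R$, then with probability at least $3/4$ there is a $u$–$v$ path in $G\cup F$ of length at most $\Lambda R$ on which fewer than $J$ edges are shortcuts or join different parts. Here $\Lambda=n^{o(1)}$, $J\le n^{o(1)}q\sqrt{x/x_0}$, and*
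$$Jx_0^\gamma\le n^{o(1)}q^{1/40}\,\Phi_r\,x^\gamma. \tag{5.1}$$

*Proof.* For $r\ge1$, apply Lemma 4.3 with $y=x_0$, using exact calls of size $x$. Then partition $G^*$ by Lemma 4.2(a). Markov's inequality gives $\Lambda=2$ and $J=n^{o(1)}\sqrt{x/x_0}$. Since $\Gamma_r^{1/2-\gamma}=\Phi_r$, inequality (5.1) follows.

For $r=0$, exact calls of size $x$ would be circular, so we recurse on the radius. Put
$$\Gamma=\Gamma_0,\qquad \eta=R/\Gamma^3,\qquad R_1=R/\Gamma,\qquad R_2=2\alpha R_1,\qquad R_3=2\alpha R_2.$$
Sample $\tilde O(\Gamma)$ pivots, at rate $\min(1,c\log n/x_0)$.

For each pivot $w$, let $A_0$ answer $(w,R_2)$, and grow $\Gamma^2$ annuli with step $\eta$. Choose an annulus $A_{a+1}\setminus A_a$ with at most a $2/\Gamma^2$ fraction of both the vertices and the total degree. Let $Y^+(w)=\mathrm{Ball}(A_a,s)$ for a uniform $s\in[0,\eta)$. This set lies between the balls of radii $R_2$ and $R_3$ around $w$, and an edge $e$ leaves it with probability at most $\ell(e)/\eta$. In the reverse graph, construct $Y^-(w)$ between radii $R_1$ and $R_2$ in the same way.

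Call a vertex *central* if it lies in $Y^-(w)\cap Y^+(w)$ for some pivot $w$. Form $G^*$ by isolating the central vertices and deleting every edge whose ends are separated by some $Y^\pm(w)$.

Let $p$ be noncentral and let $z,z'\in\mathrm{Ball}(p,R_1)$. If $d(z,z')\le R_2$ and $z$ is a pivot, then $Y^+(z)$ separates $z'$ from $p$. If $d(z,z')>R_2$ and $z'$ is a pivot, then $Y^-(z')$ separates $z$ from $p$. By Fact 3.1, balls of radius $R_1$ in $G^*$ have at most $x_0$ vertices. Partition $G^*$ by Lemma 4.2(a).

For each pivot $w$, add shortcuts of length $R_2$ from $Y^-(w)$ to $w$. Also add shortcuts of length $2\alpha R_3$ from $w$ to an answer to $(w,2R_3)$.

Cut a shortest $u$–$v$ path into at most $R/R_3+1$ subpaths of length at most $R_3$. In each, jump from the first central vertex, if there is one, through its pivot to the end of the subpath. The new length is $O(\alpha R)$. The original path crosses each $Y^\pm(w)$ at most $1+2R/\eta$ times in expectation. So $J=\tilde O(\Gamma^4)=\tilde O(q^{1/40})$ suffices.

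This construction makes $\tilde O(\Gamma^3)\le q$ queries. They form $O(1)$ rank-0 batches of radius at most $2R_3\le R/\sqrt\Gamma$. Its exact calls have size at most $x_0$ and total weight $\tilde O(\mu)$. ∎

**The hierarchy.** Set
$$k=q^{9/2},\qquad x_i=x_0/k^i,\qquad T=q\log^cn,\qquad \theta_i=\frac{\Lambda R}{JT^i}.$$
Let $L=O(1)$ be the first index with $x_L\le k$.

A *node of level $i$* is an induced subgraph of $G$ with at most $x_i$ vertices. The level-0 nodes are the parts from Lemma 5.2. Shortcuts are never inside a node. A node of level $i<L$ is partitioned into *children*, which are nodes of level $i+1$, and a *residue*. A new node consists entirely of residue.

**Preparing a node.** When a level-$i$ node is created, sample pivots at rate $\min(1,c\log n/x_{i+1})$. There are $\tilde O(k)$ of them, and at level $L$ every vertex is one. Working inside the node, compute the following for each pivot $w$:

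- for each of the $q$ queries, a fresh random ball $B^+(w)$ of scale $\theta_i$;
- for each query and each $j\le c\log n$, a fresh random ball $B_j^-(w)$ of scale $\theta_i$ in the reverse graph;
- an answer $\mathrm{Trig}(w)$ to the query $(w,\tau_i+c\alpha\theta_i\log n)$ in the reverse graph.

The radii are defined by
$$\tau_L=0,\qquad \rho_i=2\alpha(\tau_i+c\alpha\theta_i\log n),\qquad \tau_{i-1}=2cT\rho_i\log n.$$
In particular, $\rho_i=n^{o(1)}\theta_i$.

The random balls use step $\eta=\theta_i/(qk)$. Preparation therefore makes $\tilde O(qk^2)=\tilde O(q_{r+1})$ gap queries, which form $\tilde O(1)$ batches of rank $r+1$. The $\tilde O(qk)$ exact calls on annuli run in parallel. By Lemma 4.4, their expected total weight is $\tilde O(1)$ times the weight of the node. At rank $r^*$ we have $x_0=1$, so no higher rank is needed.

**Answering a query.** Initially no vertex is reached and no pivot is triggered.

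> **Algorithm 1: A round of level $i$ with a set $Z$ of unreached seeds**
>
> 1. If $i\ge1$, then in each level-$(i-1)$ node take the graph induced by the unreached residue. Reach the exact ball around the seeds in this graph, with an exponential radius of mean $\theta_i$.
> 2. In each level-$i$ node, trigger every untriggered pivot $w$ with $\mathrm{Trig}(w)\cap Z\ne\emptyset$, and reach $B^+(w)$.
> 3. If $i<L$, run a sequence of level-$(i+1)$ rounds, stopping after each with probability $1/T$. The first seeds are the vertices of $Z$ that are still unreached. If the tail of an edge $e$ inside a level-$i$ node is reached in round $t$ of this sequence, its head becomes a seed of round $t+\lceil\ell(e)/\theta_{i+1}\rceil$, provided that this round occurs and the head is still unreached.

Rounds are synchronized across all nodes. Every seed is reached during its round, since at level $L$ it triggers itself.

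A query runs $16(L+1)J+1$ rounds of level $0$. The first seeds are its sources. Every edge of $G\cup F$ is scheduled as in step 3, with delay $\lceil\ell(e)/\theta_0\rceil$. The query returns the reached set.

**Promotion.** A vertex $z$ of a level-$i$ node is *$j$-open* once all pivots $w$ of that node with $z\in B_j^-(w)$ are triggered. Number all level-$i$ rounds of the query consecutively, and define:

- $o_j(z)$, the first round after whose step 2 the vertex $z$ is $j$-open, or $\infty$ if there is none;
- $g_i(z)$, the number of rounds after whose step 2 the vertex $z$ is unreached.

The *state* of $z$ consists of $g_i(z)$ and the bits $[o_j(z)\le g_i(z)]$. We call $z$ *touched* if some bit is set.

After the query, in each node of level $i<L$, group the touched residue vertices by state. Partition each group by Lemma 4.2(a) with $\theta=\theta_i$ and $y=x_{i+1}$. The parts become new children and are prepared. Claim 5.4 below shows that the groups are thin.

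### 5.3 The Formal Analysis

**Claim 5.3.** *A query reaches only vertices within distance $n^{o(1)}R$ of its sources. A vertex reached in step 3 of a level-$i$ round is $j$-open in its level-$i$ node for every $j$.*

*Proof.* We show by downward induction that a level-$i$ round travels at most $\rho_i$ from its seeds. A sequence of $t$ such rounds then travels at most $t(\rho_i+\theta_i)\le2t\rho_i$.

Steps 1 and 2 travel at most $\rho_i$ by the choice of radii. Step 3 has at most $cT\log n$ rounds, so it travels at most $\tau_i$, inside the node. This completes the induction, and the whole query travels $O(J\rho_0)=n^{o(1)}R$.

If $z$ is reached in step 3 and $z\in B_j^-(w)$, then $w$ is within $\tau_i+c\alpha\theta_i\log n$ of a seed. So $w$ has been triggered. ∎

**Claim 5.4.** *For $i<L$, the $j$-open unreached vertices of a level-$i$ node induce a $(\theta_i,x_{i+1})$-thin graph. So does every group formed in a promotion.*

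*Proof.* Let $a,b$ be $j$-open and unreached. If more than $x_{i+1}$ vertices $z$ have $d(a,z),d(z,b)\le\theta_i$ in the node, then one of them is a pivot $w$. Since $a\in B_j^-(w)$, this pivot is triggered. Hence $b\in B^+(w)$ is reached, a contradiction.

If a group has value $g_i=t$ and bit $j$ set, all its vertices were $j$-open and unreached after step 2 of round $t$. ∎

Say that an edge $(u,v)$ inside a level-$i$ node *rises for $j$* if $o_j(u)<o_j(v)$. Algorithm 1 never refers to the balls $B_j^-$, so the course of a query is independent of them. Condition on that course, and reveal the balls in decreasing order of trigger time, starting with the untriggered pivots. If $(u,v)$ rises, the first ball containing $v$ misses $u$. By (4.1) in the reverse graph,
$$\Pr[(u,v)\text{ rises for }j]\le\ell(u,v)/\theta_i. \tag{5.2}$$

The next lemma shows that promotions do not slow later queries too much.

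**Lemma 5.5.** *Fix an initial partition and a path $P$ as in Lemma 5.2. Fix also the index of a query. However the sources are chosen from past information, the probability that this query has the first vertex of $P$ as a source and misses the last is at most $1/4$.*

*Proof.* Note that $\ell(P)/\theta_l\le JT^l$. Let $N_0<J$ count the edges of $P$ that are not inside level-0 nodes. For $l\ge1$, let $N_l$ count the edges of $P$ that are inside a level-$(l-1)$ node but inside neither its residue nor one of its children. We prove by induction over the queries that
$$\mathbb E N_l\le JT^l\quad\text{for all }l. \tag{5.3}$$
Initially $N_l=0$ for $l\ge1$. Consider a query before which (5.3) holds.

**Broken edges.** Let $e=(u,v)\in P$, with $u$ reached strictly before $v$. Suppose that $u$ is reached during a level-$l$ round and, if $l\ge1$, that $e$ is inside a level-$(l-1)$ node. We call $e$ *broken at level $l$* in the following cases:

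- (a) $e$ is counted by $N_l$.
- (b) $e$ is inside the residue of a level-$(l-1)$ node.
- (c) $e$ is inside a level-$l$ node and $u$ is reached in step 2.
- (d) $e$ is inside a level-$l$ node, $u$ is reached in step 3, and $v$ is unreached when the round ends.

If $e$ is broken at no level up to $i$, induction on the level shows that it is inside a level-$i$ node, and that both ends are reached in step 3 of the same level-$i$ round. Consequently, if $l$ is the least level at which $e$ is broken, then $v$ is reached at most $\lceil\ell(e)/\theta_l\rceil$ level-$l$ rounds after $u$, unless the query ends first.

Let $D_l$ be the sum of $\lceil\ell(e)/\theta_l\rceil$ over the edges broken at level $l$, and let $D_{L+1}=0$. By (4.1), cases (b) and (c) each have probability at most $\ell(e)/\theta_l$. In case (d), the edge is also broken at level $l+1$, and one of the next $\lceil\ell(e)/\theta_{l+1}\rceil$ coin flips stops the sequence. So the expected number of edges in case (d) is at most $\mathbb ED_{l+1}/T$. Altogether,
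$$\mathbb ED_l\le\mathbb EN_l+3\ell(P)/\theta_l+\mathbb ED_{l+1}/T,$$
and therefore
$$\mathbb ED_l\le4(L+1)JT^l. \tag{5.4}$$
If the first vertex of $P$ is a source, the last is reached by round $D_0+1$. So (5.4) and Markov's inequality give the lemma. It remains to maintain (5.3).

**Few states along $P$.** The function $g_i$ increases only along edges broken at some level $l\le i$. A level-$l$ round contains at most $(cT\log n)^{i-l}$ rounds of level $i$. So the total increase of $g_i$ along $P$ is at most
$$\sum_{l\le i}2D_l\,(cT\log n)^{i-l},$$
whose expectation is $\tilde O(JT^i)$. The range of $g_i$ is also $\tilde O(JT^i)$. By telescoping, so is its expected total decrease.

There are at most $1+\sum_{l\le i}N_l$ maximal subpaths of $P$ inside level-$i$ nodes. Cut them wherever $g_i$ changes or an edge rises for some $j$. By (5.2), the expected number of resulting stretches is $\tilde O(JT^i)$. On a stretch, $g_i$ is constant and each $o_j$ is nonincreasing, so each bit of the state changes at most once. Thus one query creates an expected $\tilde O(JT^i)$ state changes along $P$.

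**The new boundaries.** Take an edge counted by $N_{i+1}$, and consider the first promotion that moved one of its ends out of the residue. Either the two ends had different states, or the edge was cut when their group was partitioned.

Over all queries so far, there are an expected $\tilde O(qJT^i)$ state changes. The same bound therefore holds for the number of maximal subpaths of $P$ inside groups. Each group is partitioned only once, so Lemma 4.2(a) gives
$$\mathbb EN_{i+1}\le qJT^i\log^{O(L+1)}n.$$
The exponent does not depend on $T$. Choosing the exponent in $T=q\log^cn$ large enough proves (5.3). ∎

We next implement step 1, the only step of a query that needs recursion. A vertex may stay open and unreached for many rounds, and we cannot afford to process it in each of them.

**Lemma 5.6.** *Fix a query and a node of level $i<L$. Each execution of step 1 in its residue takes $\tilde O(1)$ passes of size $x_{i+1}$. Only touched vertices take part, each in an expected $\tilde O(1)$ passes over the whole query.*

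*Proof.* For each $j$, let $X_j$ be the current set of $j$-open unreached residue vertices. These vertices are touched, and $G[X_j]$ is thin by Claim 5.4. By Claim 5.3, $X_j$ contains the ball we must find.

Let $H_j$ be $G[X_j]$ without the edges that rise for $j$. Maintain the clustering of Section 4.1 on $H_j$ at scale $\theta_{i+1}/(c\log n)$. The variables $E_b$ are drawn once for this query and this $j$. Every vertex is within distance $\theta_{i+1}/2$ of its center.

**Updating.** We update the clustering before each execution of step 1. No edge of $H_j$ leads from an older vertex to a newly opened one. So a cluster that has lost no vertex keeps its center and its distances. We recompute only the new vertices and the clusters that have lost a vertex. This is an instance of Lemma 4.2(b) in the reverse graph, with offsets supplied by the $E_b$ and by the edges into the other clusters.

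**Finding the ball.** Give the seeds value $0$. Repeat the following $O(\log^2n)$ times. Apply Lemma 4.2(b) to the union of the clusters that contain a value at most the radius, and then relax the edges of $G[X_j]$ leaving that union. Only clusters that meet the ball are ever used. Return the vertices whose value is at most the radius for some $j$.

For correctness, condition on the course of the query, and fix a shortest path from a seed to a vertex of the ball. Its length is at most $c\theta_{i+1}\log n\le\theta_i$. By (5.2) and Lemma 4.1, it changes cluster $O(\log^2n)$ times in expectation, independently for each $j$. With high probability, some $j$ therefore finds the vertex.

**Charging.** Apart from its insertion, a vertex $z$ is processed only when its cluster loses a vertex. Such a loss is caused by a ball of step 1, or by a ball $B^+$ of level at most $i$. All these balls satisfy (4.1) at scale at least $\theta_{i+1}$. So the first ball to meet the cluster after an update contains its center with probability at least $1/2$. It suffices to bound how often $z$ loses its center.

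Condition on everything except the $E_b$. While $z\in X_j$, the sum $W(z)\in[1,n+1]$ never increases. Suppose it falls from $W$ to $W'$ between two updates. The center of $z$ is removed in that interval with probability at most $1-W'/W\le\ln(W/W')$. These probabilities sum to $O(\log n)$. ∎

*Proof of Proposition 5.1.* Run $O(\log n)$ independent instances of the whole structure and return the union of their answers.

**Correctness.** Claim 5.3 gives the outer containment. For the inner one, fix a query index and a pair $u,v$ with $d(u,v)\le R$. By Lemmas 5.2 and 5.5, one instance has $u$ as a source and misses $v$ with probability at most $1/2$, under every adaptive choice of sources.

For each instance, consider its largest possible conditional failure probability given its history. Given the next source set, the instances evolve independently. So the product of these quantities is a supermartingale, and all instances fail with probability $n^{-c}$. A union bound finishes the argument.

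**Height of the recursion.** An exact call of size $x$ invokes rank-0 batches on at most $x+1$ vertices. A rank-0 batch invokes calls in which either the size falls by a factor $\Gamma_0=n^{\Omega(1)}$, or the graph and rank stay the same and the radius falls by a factor $\sqrt{\Gamma_0}$. A batch of higher rank invokes exact calls of no greater size and batches of the next rank.

Hence the height is constant, and lengths remain polynomially bounded. The $n^{o(1)}$ factors in gap, work and depth compound only a constant number of times.

**Depth.** We omit the common factor $n^{o(1)}q_*^2$ and use induction.

The initial partition costs $x^\gamma$. Preparing the level-0 nodes is trivial if $x_0=1$, and otherwise costs $\Phi_{r+1}x_0^\gamma=\Phi_rx^\gamma$. All promotions together cost at most $q\Phi_{r+1}x_1^\gamma$, which is smaller.

The batch has $\tilde O(Jq^{i+1})$ rounds of level $i$. Since $k^\gamma\ge q^{2+1/40}$, Lemma 5.6 and (5.1) bound the cost of the rounds of positive level by
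$$\sum_{i=1}^{L}Jq^{i+1}x_i^\gamma=O\!\left(q^{-1/40}Jx_0^\gamma\right)\le n^{o(1)}\Phi_rx^\gamma.$$
The level-0 rounds themselves add depth $\tilde O(qJ)$. By (5.1), the omitted factor covers this.

**Work.** The nodes of each level are disjoint, and each is prepared once. A residue vertex of a node is touched in only one query, because it is then promoted. By Lemma 5.6, the recursive calls made by a batch therefore have expected total weight $\tilde O(\mu)$, regardless of $q$. Those made by an exact call have total weight $n^{o(1)}\mu$.

The remaining work is driven by events. In one query, each vertex is a seed at most once per level, each edge is scheduled at most once per level, and each pivot is triggered at most once. A node has $\tilde O(k)$ pivots, and the number of rounds is at most $n^{o(1)}q^{O(1)}x$. Including the bookkeeping for preparation, a batch thus does $n^{o(1)}q^{O(1)}\mu$ work outside its recursive calls. Summing over a recursion of constant height proves the bound. ∎

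## 6 Shortcut-Constructing Algorithm

This section proves Theorem 1.6 and then Theorem 1.2. The idea is to cover paths by overlapping small sets. Most of these sets are very small. The others are determined by a pair of sampled vertices, so duplicates can be removed across the whole graph.

### 6.1 Shortcuts in a DAG

Write $a\preceq b$ if $a$ reaches $b$, allowing $a=b$. The *interval* $[a,b]$ is $\{z:a\preceq z\preceq b\}$. A set is *convex* if it contains the interval between any two of its vertices.

To *split* a convex set, give its vertices random ranks and group them by their least-ranked ancestor and least-ranked descendant in the set. Each part is convex and lies in an interval. A fixed path meets $O(\log n)$ parts with high probability, because the minimum rank in a growing set changes $O(\log n)$ times [Coh97].

*Proof of Theorem 1.6.* Put
$$t=\lceil\log^{1/3}n\rceil,\qquad \lambda=2^t,\qquad K=\lambda^t,\qquad s=cK\log n,\qquad x_i=X/\lambda^i.$$
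A *block of level $i$* is a convex set of at most $x_i$ vertices. Splitting the DAG gives the level-0 blocks. We process the levels $0,\dots,L=\lfloor\log_\lambda X\rfloor$ in order.

At level $i$, sample one global set of pivots at rate $p_i=\min(1,s/x_i)$. In each block $C$, add an edge from every pivot to each of its descendants, and to every pivot from each of its ancestors. If $p_i=1$, the block is finished. Otherwise, with high probability:

- every block has at most $2s$ pivots;
- every interval with more than $x_{i+t}$ vertices contains a pivot;
- every interval with more than $x_{i+1}$ vertices contains more than $s/2\lambda$ pivots.

Let $\Pi(z)$ be the set of pivots in $C$ that $z$ reaches. Divide $C$ into at most $4\lambda+1$ *slabs* according to $\lfloor2\lambda|\Pi(z)|/s\rfloor$. Call a vertex *light* if it reaches no pivot in its own slab. For each pivot $w\in C$, define the convex set
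$$U_w=\{z\in C:\ w\not\preceq z,\ \ |\Pi(z)\setminus\Pi(w)|\le s/2\lambda\}.$$
Let $U_w^-$ consist of its vertices with no pivot ancestor in $U_w$. Let $U_w^+$ consist of those with no pivot descendant in $U_w$.

We create two kinds of blocks.

1. The light vertices of each slab, and the sets $U_w^\pm$, are convex and contain no pivot. Split each of these sets. The parts are blocks of level $i+t$.
2. For pivots $a\preceq b$ in $C$ with $|[a,b]|\le x_{i+1}$, make $[a,b]$ a block of level $i+1$. By convexity this interval does not depend on $C$. Keep only one copy for each pair $(a,b)$.

**Diameter.** Let $B_i$ bound the number of edges needed between reachable pairs in a level-$i$ block. Take a path from $u$ to $v$ in $C$. If $[u,v]$ contains a pivot, two edges suffice. Suppose it does not.

The initial light vertices of the path form at most $4\lambda+1$ subpaths, one per slab. The first vertex that is not light reaches a pivot $w$ in its own slab. From that vertex on, the path lies in $U_w$, since $w$ reaches no vertex of the path.

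This remainder consists of a prefix in $U_w^-$, a suffix in $U_w^+$, and possibly a middle part. The middle part lies in $[a,b]$ for some pivots $a,b\in U_w$. Since $w\not\preceq b$, every pivot of $[a,b]$ belongs to $\Pi(a)\setminus\Pi(w)$. So $[a,b]$ has at most $s/2\lambda$ pivots and is a block of level $i+1$.

Within each set that was split, every reachable pair has a path meeting $O(\log n)$ parts. Therefore
$$B_i\le B_{i+1}+O(\lambda\log n)(B_{i+t}+1).$$
Since $\lambda4^{-t}=2^{-t}=o(1/\log n)$, induction gives $B_i\le4^{L-i+1}$. The resulting diameter is $O(4^L\log n)=2^{O(\log^{2/3}n)}$.

**Cost.** Let $M_i=x_i\sum_C|C|$, summed over the blocks of level $i$. Processing this level layer by layer takes $s^{O(1)}M_i$ work and $\tilde O(h)$ depth. We have $M_0\le NX$.

There are $O(NXp_i^2)$ comparable pairs of level-$i$ pivots in the whole DAG. So blocks of the second kind contribute $O(NXs^2)$ to $M_{i+1}$. Blocks of the first kind contribute $O(s/K)M_i=O(\log n)M_i$ to $M_{i+t}$. Hence
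$$M_i\le NXs^2(c\log n)^{L/t+1}=NX\,2^{O(\log^{2/3}n)}.\qquad∎$$

### 6.2 From Shortcuts to Exact Distances

*Proof of Theorem 1.2.* Let $\beta\ge\log^4n$ be as in Theorem 1.6, and put $y=\max(1,m/(n\beta^6))$. Take $J=n^{o(1)}\sqrt{n/y}$ from Lemma 4.3. Set $h=cJ\beta$ and $R=h\log^3n$.

We first shorten the paths of length at most $R$. Apply Lemma 4.3. Since lengths are positive integers, its searches take $\tilde O(m)$ work and $\tilde O(R)$ depth by weighted breadth-first search.

If $y=1$, the paths of $G^*$ in that lemma are single vertices. Otherwise, form a DAG with vertices $(z,j)$ for integers $0\le j\le R/J$. For each edge $(u,v)$ of $G^*$, add the edges $(u,j)\to(v,j+\ell(u,v))$. This DAG has at most $n\beta^2$ vertices, each with at most $y\beta^2$ descendants. So Theorem 1.6 takes work $ny\beta^5\le m$. Turn each added edge $(u,j)\to(v,j')$ into a shortcut $(u,v)$ of length $j'-j$.

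Every path of $G^*$ of length at most $R/J$ now has a replacement of equal length with at most $\beta$ edges. Repeat the construction $O(\log n)$ times. By Markov's inequality, every pair at distance at most $R$ is then joined by a path with at most $h$ edges and extra length at most $4R/\log^4n\le h$.

For general distances, proceed in phases. In one phase, for each power of two $\Delta\le n^{O(1)}$, round the current lengths up to multiples of $2\Delta/R$ and apply the construction in that unit.

A path with at most $2h$ edges and length in $(\Delta/2,\Delta]$ has rounded length at most $R$ units. It receives a replacement with at most $h$ edges and error at most $3h$ units, which is $O(\Delta/\log^3n)$. Thus a phase turns any path of at most $2^jh$ edges into one of at most $2^{j-1}h$ edges, with stretch $1+O(\log^{-3}n)$. It adds $\tilde O(m)$ shortcuts, where $m$ is the original number of edges.

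After $O(\log n)$ phases, one more rounded search for each $\Delta$ gives $(1+O(\log^{-2}n))$-approximate distances. The total work is $\tilde O(m)$ and the depth is $n^{o(1)}R=n^{1+o(1)}/\sqrt m$. Theorem 3.2 makes the distances exact. ∎
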